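\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\PGL}{PGL}
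\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SL}{SL}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\frp}{\mathfrak p}
\newcommand{\frq}{\mathfrak q}
\newcommand{\fro}{\mathfrak o}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\geo}{\mathrm{geo}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\scn}{\mathrm{sc}}
\newcommand{\Fb}{\overline F}
\newcommand{\Qb}{\overline Q}

\begin{document}

\title{The Sato--Tate law for Anderson $A$-motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Sato--Tate law for pure, and more generally mixed, $A$-motives of generic characteristic over global function fields.
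Over a finite extension of the base field, the normalized Frobenius classes are equidistributed in a compact open subgroup of a uniquely determined reductive group over the completion at $\infty$.
This group differs from the algebraic monodromy group by purely inseparable isogenies, which disappear in large characteristic.
As an application, we obtain the joint Sato--Tate law for non-isogenous Drinfeld modules.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
The normalized Frobenius classes of an elliptic curve over $\bQ$ without complex multiplication are equidistributed in $\mathrm{SU}(2)$ \cite{BGHT11}.
Serre \cite{Ser94} conjectured such a law for every motive over a number field, with $\mathrm{SU}(2)$ replaced by a compact form of a reductive group attached to the motive.

For Drinfeld modules and for the $A$-motives of Anderson \cite{And86}, Frobenius polynomials have coefficients in a global function field $Q$, and the real numbers are replaced by a completion $F=Q_\infty$.
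Yu \cite{Yu03} attached to a Drinfeld module a representation of the Weil group in the unit group of a division algebra over $F$, which governs the $\infty$-adic distribution of these polynomials.
Zywina \cite{Zyw16} proved the Sato--Tate law for Drinfeld modules of generic characteristic: the image of Yu's representation is open in the centralizer of the endomorphisms.
Mornev and Pink \cite{MP25} have constructed such Weil representations for all $A$-motives.

Once the representation exists, Chebotarev's theorem gives equidistribution in its normalized image, and the problem is to determine this compact group.
A compact group of real matrices is always algebraic.
By contrast, a Zariski dense compact subgroup of a reductive group over $F$ can be procyclic, or can be defined over a small subfield.
As far as we know, the problem has remained open beyond the case of Drinfeld modules.
We solve it for all mixed $A$-motives over global function fields of generic characteristic, with no condition on the rank, the prime $p$, the endomorphisms, or uniformizability.

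\subsection{Notation}
Throughout, $Q$ is a global field of characteristic $p$ with field of constants $\bF_q$, and $A\subset Q$ is the ring of functions whose only pole is a fixed place $\infty$.
We put $F=Q_\infty$ and choose a uniformizer $z\in Q$ at $\infty$.
We fix algebraic closures $\Qb\subset\Fb$.
The extension $F/Q$ is separable, so $\Qb\cap F^\sep=Q^\sep$.
For a place $\lambda$ of $\Qb$, the valuation $\ord_\lambda$ extends the normalized valuation of $Q$.
We write $\Fr$ for the map $x\mapsto x^p$.

Let $K$ be a global field with an $\bF_q$-embedding $\gamma\colon Q\to K$.
Put $\Gal_K=\Gal(K^\sep/K)$ and $\Gal_K^\geo=\Gal(K^\sep/K\overline\bF_q)$.
For a place $v$ of $K$, we denote by $\deg v$ the degree of its residue field over $\bF_q$, by $\frp_v$ the place of $Q$ below it, and by $\Frob_v$ a geometric Frobenius element.
We say that $v$ has \emph{relative degree one} if $\deg v=\deg\frp_v$.
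These places have Dirichlet density one.

Finally, we fix a non-constant element $t\in A$ which has only one zero $\fro$.
It exists because the class group of $A$ is finite.
For $A=\bF_q[t]$ one can take the variable $t$.

\subsection{Normalized Frobenius polynomials}
Let $M$ be a mixed $A$-motive of rank $r$ over $K$ (Definition \ref{def.mixed}).
Each root $\alpha$ of its Frobenius polynomial at $v$ satisfies $|\alpha|_\infty=|t|_\infty^{w\deg v}$, where $w\in\bQ$ is the slope of the pure piece to which $\alpha$ belongs.
We fix roots of $t$ and put
\[
P_v^\natural(X)=\prod_\alpha\bigl(X-\alpha\, t^{-w\deg v}\bigr).
\]
In \S\ref{ss.rho} we construct a continuous semisimple representation
\[
\rho\colon\Gal_K\longrightarrow\GL_r(\Fb)\qquad\text{with}\qquad\det\bigl(X-\rho(\Frob_v)\bigr)=P_v^\natural(X)
\]
for almost all $v$.
Let $G$ be the identity component of the Zariski closure of its image.
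It is a reductive group over $\Fb$.

\begin{definition}\label{def.model}
A \emph{model} of $\rho$ consists of a finite separable extension $K'/K$, a connected reductive group $H$ over $F$, a continuous homomorphism $\varrho\colon\Gal_{K'}\to H(F)$ with Zariski dense image, and a group isomorphism $\iota\colon H(\Fb)\to G(\Fb)$ with Zariski closed graph, such that $\iota\circ\varrho=\rho|_{\Gal_{K'}}$.
\end{definition}

The graph of $\iota$ maps to $H_{\Fb}$ and to $G$ by purely inseparable isogenies.
Thus $\iota$ and $\iota^{-1}$ become algebraic after composition with a power of $\Fr$.

\subsection{Main theorem}
Our main result is the following.

\begin{theorem}[$=$ Theorem \ref{thm.open} and Corollary \ref{cor.equi}]\label{thm.intro}
Let $M$ be a mixed $A$-motive over $K$.
Then $\rho$ has a model for which
\[
\Gamma:=\varrho(\Gal_{K'})=\varrho(\Gal^\geo_{K'})
\]
is an open subgroup of $H(F)$.
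The pair $(H,\iota)$ is unique up to isomorphism.
The classes $\varrho(\Frob_v)$ of the places $v$ of $K'$ of a given degree become equidistributed for the Haar measure of $\Gamma$ as the degree tends to infinity.
\end{theorem}

We call $H$ the \emph{Sato--Tate group} of $M$.
In general $\iota$ is not an isomorphism of algebraic groups (Example \ref{ex.insep}).
This can happen only when $p$ is small compared with $r$ and with the height $h$ of Definition \ref{def.mixed}.

\begin{corollary}[$=$ Corollary \ref{cor.large}]
If $p>r!\,(h\cdot r!)^r$, then $\iota$ is an isomorphism of algebraic groups, so that $\Gamma$ is open in an $F$-form of $G$.
\end{corollary}

The proof of Theorem \ref{thm.intro} has three steps.
\begin{itemize}
\item[(1)] A model can be lifted through only finitely many purely inseparable isogenies. We show this with Serre's method of Frobenius tori \cite{Ser81}. Hence there is a maximal model.
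\item[(2)] In a maximal model, $\Gamma$ contains the image of an open subgroup of the simply connected cover $H^\scn(F)$ of the derived group. As in \cite{Pin97,Zyw16}, this rests on Pink's theorem on compact subgroups \cite{Pin98} and on a study of trace fields.
\item[(3)] The remaining abelian quotient of $\Gamma$ obeys an algebraic reciprocity law. If this quotient were too small, the model could be lifted further.
\end{itemize}
The use of a maximal lift has a counterpart over number fields in the work of Serre \cite{Ser94} and Wintenberger \cite{Win95}.
For the characters of $H$, the reciprocity law is close to B\"ockle's theorem on compatible systems of characters \cite{Boc13}.

The characters do not suffice for (3).
For instance, $\PGL_p$ has none, while the image of $\SL_p(F)$ in $\PGL_p(F)$ has the infinite cokernel $F^\times/F^{\times p}$.
We embed such quotients into differentials by $\dlog$.
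We then show that the resulting additive Galois characters come from extensions of motives, and this controls their poles.

\begin{remark}
Frobenius polynomials see only the semisimplification of a representation.
Accordingly, we make no assertion about unipotent radicals.
\end{remark}

As an application, we prove that non-isogenous Drinfeld modules without complex multiplication have independent Sato--Tate laws, up to finite index and the forced equality of determinants (Theorem \ref{thm.joint}).
The corresponding question at finite places is studied for two Drinfeld modules by Duan and Fang \cite{DF26}.

\subsection{Organization}
Section 2 constructs $\rho$ and proves the rationality statements on which everything else depends.
Steps (1) and (2) occupy \S3.
Step (3) and the main results are in \S4, and \S5 treats products of Drinfeld modules.

\section{$A$-motives and their $\infty$-adic representations}

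\subsection{Definitions}
Put $A_K=A\otimes_{\bF_q}K$, and let $\sigma$ be the endomorphism $a\otimes x\mapsto a\otimes x^q$.
Let $J$ be the kernel of the map $A_K\to K$ given by $\gamma$.
An \emph{$A$-motive} over $K$ is a finitely generated projective $A_K$-module $M$ with an isomorphism $\tau\colon\sigma^*M[J^{-1}]\to M[J^{-1}]$.
We also regard $\tau$ as a $\sigma$-linear map.

For almost all $v$, the motive $M$ has a reduction at $v$, on which $\tau^{\deg v}$ acts linearly.
Its characteristic polynomial $P_v$ lies in $Q[X]$.
Suppose that $J^h\tau$ and $J^h\tau^{-1}$ are integral.
The product of the $\deg v$ conjugates of the reduction of $J$ under $\sigma$ is $\frp_v^{\deg v/\deg\frp_v}$.
Hence every root $\alpha$ of $P_v$ satisfies
\begin{equation}\label{eq.val}
\ord_\lambda\alpha=0\quad(\lambda\nmid\frp_v\infty),\qquad|\ord_\lambda\alpha|\le h\,\frac{\deg v}{\deg\frp_v}\quad(\lambda\mid\frp_v).
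\end{equation}

\begin{definition}\label{def.mixed}
We say that $M$ is \emph{pure of slope $w$} if $w=a/b$ with $b\ge1$ and the completion $M\otimes_{A_K}(F\widehat\otimes K)$ contains a lattice on which $t^{-a}\tau^b$ induces an isomorphism.
This is Anderson's purity, with weight $w\deg t$.
We say that $M$ is \emph{mixed} if it is a successive extension of pure motives $M_i$.
Its \emph{height} is the least integer $h\ge1$ such that $J^h\tau$ and $J^h\tau^{-1}$ are integral on all $M_i$.
\end{definition}

Let $B\subset Q$ be the ring of functions whose only pole is $\fro$.
We define $B$-motives over $K$ in the same way, and \eqref{eq.val} holds for them with $\fro$ in place of $\infty$.
Since $\infty$ is a prime of $B$, a $B$-motive $N$ has a rational Tate module
\[
V(N)=\bigl(N\otimes_{B_K}(F\widehat\otimes K^\sep)\bigr)^{\tau=1}.
\]
This is an exact tensor functor from $B$-motives up to isogeny to continuous $F$-representations of $\Gal_K$.
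For almost all $v$, the representation $V(N)$ is unramified at $v$, and $\Frob_v$ corresponds functorially to $\tau^{\deg v}$ on the reduction.
We shall use the Tate conjecture, proved by Taguchi and Tamagawa, and the semisimplicity theorem.

\begin{theorem}[\cite{Tag95,Sta10}]\label{thm.tate}
For $B$-motives $N,N'$ over $K$, one has
\[
\Hom(N,N')\otimes_BF\cong\Hom_{\Gal_K}(V(N),V(N')).
\]
If $N$ is simple up to isogeny, then $V(N)$ is semisimple.
\end{theorem}

\subsection{The Sato--Tate representation}\label{ss.rho}
Let $M$ be pure, with $a,b$ as in Definition \ref{def.mixed}.
Consider
\[
N=M\otimes_AA[t^{-1}][Y]/(Y^b-t^a),\qquad\tau_N=Y^{-1}\tau.
\]
We have $\tau_N^b=t^{-a}\tau^b$, so $\tau_N^b$ induces an isomorphism on some lattice $L$ in the completion of $N$ at $\infty$.
Then $\tau_N$ induces an isomorphism on the lattice spanned by $L,\tau_NL,\dots,\tau_N^{b-1}L$.
This lattice extends $N$ to a $B$-motive, which we still call $N$.

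The module $V(N)$ is free over $F[Y]/(Y^b-t^a)$, of the same rank as $M$.
Specializing $Y$ to $t^{a/b}\in\Qb$, we get a representation over $\Fb$ with Frobenius polynomials $P_v^\natural$.
For a mixed motive, we define $\rho$ as the direct sum over the pure pieces of the semisimplifications of these representations.
It is defined over a finite extension of $F$.
Up to semisimplification, duality and unramified twists, it is the Weil representation of \cite{Yu03,MP25}.

\begin{lemma}\label{lem.val}
For almost all $v$, a root $\beta$ of $P_v^\natural$ which belongs to a piece of slope $w$ has the following properties.
\begin{itemize}
\item[(1)] It is a unit at all places not above $\frp_v$ or $\fro$.
\item[(2)] For $\lambda\mid\fro$, one has $\ord_\lambda\beta=-w\deg v\cdot\ord_\fro t$.
\item[(3)] If $v$ has relative degree one, then $|\ord_\lambda\beta|\le h$ for $\lambda\mid\frp_v$.
\end{itemize}
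\end{lemma}

\begin{proof}
Apply \eqref{eq.val} to $N$ for (1), and to the pure piece itself for (2) and (3).
\end{proof}

\subsection{Motivic functions}
Let $\cM_F$ be the $F$-span of the matrix coefficients of all $V(N)$, and let $\cM$ be its $\Fb$-span.
These are algebras of functions on $\Gal_K$, stable under $g\mapsto g^{-1}$.

\begin{definition}
A function $f\colon\Gal_K\to\Fb$ is \emph{motivic} if $f^{p^n}\in\cM$ for some $n\ge0$.
\end{definition}

Motivic functions form an algebra, which contains the entries of $\rho$ and of its dual.
They remain motivic on open subgroups.
It follows that for every model and every regular function $f$ on $H_{\Fb}$, the function $f\circ\varrho$ is motivic.

The next lemma uses a version of the prolongations of Maurischat \cite{Mau18}.

\begin{lemma}\label{lem.der}
If $f$ is motivic and has values in $F^\sep$, then $df/dz$ is motivic.
\end{lemma}

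\begin{proof}
Let $\partial^{[j]}$ be the Hasse derivatives of $F^\sep$ with respect to $z$.
We first show that they preserve $\cM_F$.
Take $m$ with $q^m>j$, and let $B_0\subset B$ and $F_0\subset F$ be the subrings of $q^m$-th powers.
For a $B$-motive $N$, the module $B\otimes_{B_0}N$ with the map $1\otimes\tau$ is again a $B$-motive, because $J^{q^m}$ is generated by elements of $B_0\otimes K$.
Its Tate module is $F\otimes_{F_0}V(N)$.
Write a matrix coefficient of $V(N)$ as $u=\sum_{i<q^m}z^iu_i$, where the $u_i$ have values in $F_0$.
Then the $u_i$ are matrix coefficients of $F\otimes_{F_0}V(N)$, and so $\partial^{[j]}u=\sum_i\binom ijz^{i-j}u_i$ lies in $\cM_F$.

Now let $f^{p^n}\in\cM$.
Applying an $F^\sep$-linear retraction $\Fb\to F^\sep$ to the coefficients, we see that $f^{p^n}$ is an $F^\sep$-linear combination of elements of $\cM_F$.
By the Leibniz rule, $(df/dz)^{p^n}=\partial^{[p^n]}(f^{p^n})$ lies in $\cM$.
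\end{proof}

\begin{proposition}\label{prop.rat}
Let $\eta\colon\Gal_K\to\GL_m(\Fb)$ be a homomorphism with motivic entries.
There is a finite extension of $Q$ which contains the coefficients of $\det(X-\eta(\Frob_v))$ for almost all $v$.
\end{proposition}

\begin{proof}
After composing with a power of $\Fr$, the entries lie in $\cM$.
Then $\eta$ is a subquotient of some $V(N)\otimes_F\Fb$.
So we may assume that $\eta$ is irreducible and that $N$ is simple.

Let $Z$ be the center of $\End(N)\otimes_BQ$, which is a finite extension of $Q$.
By Theorem \ref{thm.tate}, the image of $F[\Gal_K]$ in $\End V(N)$ is a semisimple algebra with center $Z\otimes_QF$.
Hence, for some homomorphism $Z\otimes_QF\to\Fb$, the representation $V(N)\otimes_{Z\otimes F}\Fb$ is a multiple $\eta^{\oplus e}$.
Its Frobenius polynomials are the $Z$-linear characteristic polynomials of $\tau^{\deg v}$, so they lie in $Z[X]$.
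Those of $\eta$ therefore lie in $Z^{1/p^k}[X]$, where $p^k$ is the $p$-part of $e$.
\end{proof}

\begin{proposition}\label{prop.add}
Let $\psi\colon\Gal_K\to\Fb$ be a motivic additive character.
Let $\Sigma$ be a set of places such that $\psi(\Frob_v)\in\Qb$ for $v\in\Sigma$.
There are a finite extension $E/Q$ and a finite set $S_0$ of places of $Q$ such that, for almost all $v\in\Sigma$, the element $\psi(\Frob_v)$ lies in $E$ and is integral outside $S_0\cup\{\frp_v\}$.
\end{proposition}

\begin{proof}
Let $\mathbf 1$ be the unit $B$-motive.
An extension $N'$ of $\mathbf 1$ by $\mathbf 1$ in the isogeny category is given by $\tau=\left(\begin{smallmatrix}1&f\\0&1\end{smallmatrix}\right)$ with $f\in(Q\otimes K)[J^{-1}]$.
Its Tate module defines an additive character $\psi_{N'}$, and
\[
\psi_{N'}(\Frob_v)=\sum_{i<\deg v}\sigma^i(f\bmod v)
\]
for almost all $v$.
This lies in $Q$ and is integral outside $\frp_v$ and a fixed finite set.

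We claim that every additive character in $\cM_F$ is an $F$-linear combination of characters $\psi_{N'}$.
Such a character defines a two-dimensional unipotent subquotient of a power of some $V(N)$, and we may assume that $N$ contains $\mathbf 1$.
The subquotients of powers of $N$ in the isogeny category form the category of finite modules over a finite-dimensional $Q$-algebra $R$ \cite[\S2]{Del90}.
Put $R_F=R\otimes_QF$ and $\Phi=V(R)\otimes_{R_F}(-)$, so that $\Phi(N'\otimes_QF)=V(N')$.

We argue as in \cite{Sta10}.
Since $F/Q$ is separable, $\rad R_F=(\rad R)\otimes_QF$.
Hence the exactness of $V$ implies that of $\Phi$, and by Theorem \ref{thm.tate} the functor $\Phi$ sends simple modules to semisimple representations.
By the same theorem, $\Phi$ is fully faithful on modules of the form $N'\otimes_QF$.
Every finite $R_F$-module is both a kernel and a cokernel of a map between such modules, so $\Phi$ is fully faithful.
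It therefore preserves simple objects, and by induction on the length its image is closed under subquotients.
The claim now follows from
\[
\Ext^1_{R_F}(\mathbf 1\otimes F,\mathbf 1\otimes F)=\Ext^1_R(\mathbf 1,\mathbf 1)\otimes_QF.
\]

Write $\psi^{p^n}\in\cM$ in an $F$-basis of $\Fb$.
The components are additive characters in $\cM_F$.
Thus $\psi^{p^n}=\sum_ia_i\psi_{N_i'}$ with $a_i\in\Fb$.
Applying a $\Qb$-linear retraction $\Fb\to\Qb$ to the $a_i$ does not change the values at $\Frob_v$ for almost all $v\in\Sigma$.
The proposition follows.
\end{proof}

\section{Models of the monodromy group}

In \S3 and \S4 we freely replace $K$ by finite separable extensions, which does not change $G$.
We assume that $\rho(\Gal_K)\subset G(\Fb)$.
After a constant field extension, we also have $w\deg v\in\bZ$ for all slopes $w$ and all $v$, so that $P_v^\natural\in Q[X]$.

\subsection{Generic places}
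Fix a maximal torus $T\subset G$ with character group $\Lambda$.
The $r$ weights of $\rho$ generate $\Lambda$, and we view $\Lambda[1/p]$ as a group of functions on $T(\Fb)$.
Let $s_v\in T(\Fb)$ be conjugate in $G$ to the semisimple part of $\rho(\Frob_v)$.

\begin{lemma}\label{lem.chi}
Let $\chi\in\Lambda[1/p]$.
For almost all $v$ of relative degree one, $\chi(s_v)$ lies in $\Qb$ and is a unit outside $\frp_v$ and $\fro$.
Its valuations above $\frp_v$ are bounded independently of $v$, and its valuations above $\fro$ are all equal.
The latter vanish if $\chi$ is a rational multiple of a root.
\end{lemma}

\begin{proof}
Some $p^n$-th power of $\chi$ is a monomial in the weights, so the first assertions follow from Lemma \ref{lem.val}.
The reflection in a root moves some weight to another weight of the same pure piece.
The root is a rational multiple of their difference, which gives the last assertion.
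\end{proof}

For $v$ of relative degree one and $\lambda\mid\frp_v$, define $\nu_\lambda\in\Hom(\Lambda,\bQ)$ by $\nu_\lambda(\chi)=\ord_\lambda\chi(s_v)$.

\begin{lemma}\label{lem.generic}
There is a non-empty Zariski open subset $G^\sharp\subset G$, stable under conjugation and consisting of regular semisimple elements, with the following property.
For almost all $v$ of relative degree one with $\rho(\Frob_v)\in G^\sharp$, the $\nu_\lambda$ span $\Hom(\Lambda,\bQ)$.
\end{lemma}

\begin{proof}
The splitting field $L_v$ of $P_v^\natural$ has degree dividing $r!$ over $Q$.
So $\nu_\lambda$ takes values in $\frac1{r!}\bZ\cap[-h,h]$ on the weights, and it lies in a finite set independent of $v$.
For each subset of this set which does not span, choose a non-zero $\chi\in\Lambda$ orthogonal to it.

If the $\nu_\lambda$ do not span, then for one of these $\chi$ the element $\chi(s_v)$ is a unit outside $\fro$.
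Its valuations above $\fro$ are equal, so it is a constant of $L_v$.
Its order then divides $e=\prod_{i\le r!}(q^i-1)$.
Take the product of the functions $\chi^e-1$ over all Weyl conjugates of the chosen characters, and of the functions $\alpha-1$ over all roots $\alpha$.
This product is Weyl invariant, so it extends to a class function on $G$.
We let $G^\sharp$ be the locus where it does not vanish.
\end{proof}

We call the places in Lemma \ref{lem.generic} \emph{generic}, and we use the same $G^\sharp$ for all finite separable extensions of $K$.
Since $G$ is connected, every non-empty open subset of $\Gal_K$ has Zariski dense image.
By Chebotarev's theorem, it contains Frobenius elements of a set of generic places of positive density.

\subsection{Maximal models}

\begin{lemma}\label{lem.exist}
A model exists.
If $p>r$, there is one for which $\iota$ is an isomorphism of algebraic groups.
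\end{lemma}

\begin{proof}
For some $n$, the representation $\Fr^n\circ\rho$ is defined over a finite Galois extension of $F$.
Let $\varrho$ be its restriction of scalars to $F$.
The characteristic polynomials of $\rho$ lie in $F[X]$.
By the Brauer--Nesbitt theorem, $\varrho\otimes\Fb$ is therefore a multiple of $\Fr^n\circ\rho$.
So the Zariski closure of the image of $\varrho$ is a model.

If $p>r$, the trace form on the $\Fb$-span of $\rho(\Gal_K)$ is non-degenerate.
As the traces lie in $F$, the $F$-span of $\rho(\Gal_K)$ is an $F$-form of this semisimple algebra, and it splits over $F^\sep$.
Hence we can take $n=0$.
\end{proof}

A \emph{morphism of models} is an $F$-homomorphism $H'\to H$ which carries $\varrho'$ to $\varrho$ on an open subgroup of $\Gal_K$.
It is compatible with $\iota'$ and $\iota$, so it is a purely inseparable isogeny.
A model $H$ is \emph{maximal} if every morphism of models $H'\to H$ is an isomorphism.
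Note that for any purely inseparable isogeny, $H'(F)\to H(F)$ is a closed embedding of topological groups.

In a model, $\iota^{-1}(T)$ is a maximal torus of $H_{\Fb}$.
Its character group $\Lambda(H)$ is a lattice in $\Lambda[1/p]$.

\begin{proposition}\label{prop.max}
Let $p^e$ be the largest power of $p$ which is at most $r!\,(h\cdot r!)^r$.
Then $\Lambda(H)\subset p^{-e}\Lambda$ for every model $H$.
Every model receives a morphism from a maximal one.
\end{proposition}

\begin{proof}
Take a generic place $v$ of the field $K'$ of the model.
The element $\varrho(\Frob_v)\in H(F)$ is regular semisimple, so it lies in a maximal $F$-torus, and this torus splits over $F^\sep$.
Hence
\begin{equation}\label{eq.sep}
\chi(s_v)\in F^\sep\cap\Qb=Q^\sep\qquad\text{for all }\chi\in\Lambda(H).
\end{equation}
This element is also purely inseparable over $L_v$, so it lies in $L_v$.
Thus $r!\,\nu_\lambda(\chi)\in\bZ$.

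Let $k\le r$ be the rank of $\Lambda$.
Any $k$ independent forms $r!\,\nu_\lambda$ embed $\Lambda+\Lambda(H)$ into $\bZ^k$.
The images of $k$ independent weights span a subgroup of index at most $k!\,(h\cdot r!)^k$.
The index of $\Lambda$ in $\Lambda+\Lambda(H)$ is a power of $p$, and the first assertion follows.

For a morphism $H'\to H$, we have $\Lambda(H)\subset\Lambda(H')$, and each root of $H$ is $p^m$ times the corresponding root of $H'$ for some $m\ge0$.
If the lattices and the roots agree, the morphism is an isomorphism.
Inside $p^{-e}\Lambda$, both can change only finitely many times.
\end{proof}

\subsection{The derived group}
Let $H^\ad$ be the adjoint group of $H$.
The commutator map lifts to a morphism $H^\ad\times H^\ad\to H^\scn$, whose values are called generalized commutators.
We use the following form of Pink's theorem.

\begin{theorem}[{\cite[Theorem 0.2]{Pin98}}]\label{thm.pink}
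Let $F_1,\dots,F_m$ be local fields of characteristic $p$, and let $G_i$ be an absolutely simple adjoint group over $F_i$.
Let $\Gamma\subset\prod_iG_i(F_i)$ be a compact subgroup whose image in each $G_i$ is Zariski dense.
Then there are a closed subring $\bigoplus_j\cE_j\subset\bigoplus_iF_i$ which is a direct sum of local fields, absolutely simple adjoint groups $\cP_j$ over $\cE_j$, and isogenies $\cP_{j(i)}\otimes F_i\to G_i$, where $\cE_{j(i)}$ is the factor which embeds into $F_i$, with the following property.
The group $\Gamma$ is the image of a compact subgroup of $\prod_j\cP_j(\cE_j)$ whose generalized commutators topologically generate an open subgroup of $\prod_j\cP_j^\scn(\cE_j)$.
\end{theorem}

The next lemma will show that the fields $\cE_j$ contain $F$ up to Frobenius.

\begin{lemma}\label{lem.two}
Let $\kappa,\kappa'\colon Q\to L$ be embeddings into a global field.
Suppose that, for a set of places $\frp$ of $Q$ of positive density, some place $\frq$ of $L$ lies over $\frp$ through both $\kappa$ and $\kappa'$.
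Then $\kappa=\Fr^e\circ\kappa'$ for some $e\in\bZ$.
\end{lemma}

\begin{proof}
Suppose not, and fix finitely many generators $a\in A$ of the field $Q$.
Let $\frp$ have degree $n$ over $\bF_p$.
The two embeddings of its residue field into that of $\frq$ differ by $\Fr^{\pm e}$ with $0\le e\le n/2$.
So $\frq$ is a common zero of the functions $\kappa(a)-\kappa'(a)^{p^e}$, or a common zero of the functions $\kappa(a)^{p^e}-\kappa'(a)$.
Each family has a non-zero member, which has $O(p^e)$ zeros.
Hence only $O(p^{n/2})$ places $\frp$ of degree $n$ occur, and they have density zero.
\end{proof}

\begin{proposition}\label{prop.der}
In a maximal model, $\varrho(\Gal_{K'}^\geo)$ contains the image of an open subgroup of $H^\scn(F)$.
\end{proposition}

\begin{proof}
We may assume that $K'=K$.
Write $H^\ad=\prod_i\Res_{F_i/F}G_i$ with $F_i\subset F^\sep$ and $G_i$ absolutely simple.
We apply Theorem \ref{thm.pink} to the image of $\Gal_K$ in $H^\ad(F)$.
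Let $e_i\colon\cE_{j(i)}\to F_i$ be the embeddings.
Isogenies between adjoint groups are purely inseparable, so we obtain continuous homomorphisms $\varrho_j\colon\Gal_K\to\cP_j(\cE_j)$.

\emph{Step 1: the trace fields.}
Fix $j$, and let $i$ range over the indices with $j(i)=j$.
Let $E_0\subset\cE_j$ be generated by the coefficients of the characteristic polynomials of $\Ad\varrho_j(\Frob_v)$ for almost all $v$.
The representation $e_i\circ\Ad\varrho_j$ has motivic entries.
By Proposition \ref{prop.rat}, the field $e_i(E_0)$ lies in a finite extension of $Q$.
In particular, only finitely many elements of $E_0$ are algebraic over $\bF_p$.
By Zariski density, for a set of generic $v$ of positive density, $\Ad\varrho_j(\Frob_v)$ has an eigenvalue $\beta_v$ which is not a root of unity.
It follows that $E_0$ is a global field.

Extend each $e_i|_{E_0}$ to an isomorphism $\overline E_0\to\Qb$.
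Consider the finitely many embeddings
\[
\kappa=s\circ e_i^{-1}|_Q\colon Q\longrightarrow\overline E_0,\qquad s\in\Aut(\overline E_0/E_0).
\]
Choose a place of $\overline E_0$ at which $\beta_v$ is not a unit.
The element $e_i(s^{-1}\beta_v)$ is an eigenvalue of $e_i\Ad\varrho_j(\Frob_v)$.
It is therefore the value at $s_v$ of a rational multiple of a root, and by Lemma \ref{lem.chi} it is a unit outside $\frp_v$.
So the chosen place lies over $\frp_v$ through every $\kappa$.
By Lemma \ref{lem.two}, all the $\kappa$ differ by powers of $\Fr$.
An equality $s\circ\kappa=\Fr^e\circ\kappa$ forces $e=0$, since the orbit of $\kappa$ is finite.
Thus each $\kappa(Q)$ is purely inseparable over $E_0$.

\emph{Step 2: the fields $\cE_j$ as extensions of $F$.}
By Step 1, there is an embedding $\kappa\colon Q\to E_0$ such that $e_i\circ\kappa=\Fr^{m_i}$ for integers $m_i$.
Since $e_i$ is a closed embedding, $\kappa$ extends continuously to $F\to\cE_j$.
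We replace $\kappa$ by $\Fr^{-1}\circ\kappa$ as long as the image stays in $\cE_j$.
Then $\kappa(z)$ is not a $p$-th power, so $\kappa$ makes $\cE_j$ a finite separable extension of $F$.
As $\Fr^{m_i}(F)\subset F_i\subset F^\sep$, we have $m_i\ge0$.
Thus $e_i$ is an $F$-embedding $\cE_j\to\Fb$ followed by a non-negative power of $\Fr$.

\emph{Step 3: use of maximality.}
Put $\cP=\prod_j\Res_{\cE_j/F}\cP_j$ and $\varrho_\cP=(\varrho_j)_j$.
Step 2 and its conjugates under $\Gal(F^\sep/F)$ give an algebraic homomorphism $u\colon\cP_{\Fb}\to H^\ad_{\Fb}$ which carries $\varrho_\cP$ to the projection of $\varrho$.
It is surjective by Zariski density.
It is injective on points, because every $F$-embedding of every $\cE_j$ occurs in its definition.

Hence the Zariski closure of the image of $(\varrho,\varrho_\cP)$ in $H\times\cP$ maps bijectively to $H$, and it is a model.
By maximality it is the graph of a surjective $F$-homomorphism $H\to\cP$.
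This homomorphism factors through $H^\ad$, because $\cP$ is adjoint.
The resulting surjection $H^\ad\to\cP$ has the left inverse $u$, so it is an isomorphism.

By Theorem \ref{thm.pink}, the generalized commutators of $\varrho(\Gal_K)$ now topologically generate an open subgroup of $H^\scn(F)$.
Their images in $H(F)$ are ordinary commutators, and these lie in the compact group $\varrho(\Gal_K^\geo)$.
\end{proof}

\section{Openness of the Sato--Tate group}

\subsection{Reciprocity laws}
Let $E\subset Q^\sep$ be a finite Galois extension of $Q$, and suppose that $\gamma$ has been extended to $E\to K$.
Let $T_E$ be the $F$-torus with $T_E(F)=(E\otimes_QF)^\times$.
The elements $s\in\Gal(E/Q)$ form a basis of its character group.
Let $U$ be the product of the unit groups of $K$ at the places above $\infty$.
The norm $\Nm\colon U\to T_E(F)$ is an open map, since a separable norm is smooth and a purely inseparable norm of local fields is a homeomorphism.
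Let $\rec$ be the Artin map which sends uniformizers to arithmetic Frobenius elements.

We treat two kinds of characters together, and write both additively.
\begin{itemize}
\item[(m)] The values lie in $(F^\sep)^\times$, the map $\ell$ is the identity, and coefficients are taken in $\bZ$.
\item[(a)] The values lie in $\Omega=F^\sep dz$, the map $\ell$ is $\dlog$, and coefficients are taken in $\bF_p$.
\end{itemize}

\begin{lemma}\label{lem.rec}
Let $\psi$ be a continuous character of $\Gal_K$ of one of these kinds, defined over a finite extension of $F$ and unramified almost everywhere.
Assume the following for almost all generic $v$.
\begin{itemize}
\item[(m)] The element $\psi(\Frob_v)$ lies in $E^\times$ and is a unit outside $\frp_v$ and $\fro$. Its valuations above $\frp_v$ are bounded independently of $v$, and those above $\fro$ are equal.
\item[(a)] The element $\psi(\Frob_v)$ lies in $\dlog E^\times$. Its poles lie above $\frp_v$ or in a fixed finite set.
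\end{itemize}
Then there are unique coefficients $c_s$ such that
\[
\psi(\rec x)=\sum_{s\in\Gal(E/Q)}c_s\,\ell(s\Nm x)
\]
for all $x\in U$ close to $1$.
If all $c_s$ vanish, then $\psi$ has finite image.
\end{lemma}

\begin{proof}
Let $S$ be a finite set of places of $K$ which contains those above $\fro$ and $\infty$ and those where $\psi$ ramifies.
Let $\varpi$ be the image in the id\`eles of $K$ of a uniformizer of $Q_\fro$, and put
\[
\cU=\varpi^{\widehat\bZ}\times\prod_{v\in S}\mathcal O_v^\times.
\]
By class field theory, $\rec$ maps $\cU$ onto an open subgroup of the Galois group of the maximal abelian extension unramified outside $S$.
Its kernel is the group of non-zero constants of $K$.

Let $v\notin S$ be generic with $\Frob_v\in\rec(\cU)$.
Then there is $x\in K^\times$ whose divisor is $v$ minus a multiple of the pull-back of $\fro$.
Its $S$-component $x_S\in\cU$ satisfies $\rec x_S=\Frob_v$.
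We may multiply $x$ by any non-zero constant, so the elements $x_S$ are dense in $\cU$.
This remains true if finitely many $v$ are discarded.

Since $v$ has relative degree one, $\frp_v$ splits completely in $E$ for almost all such $v$.
The divisor of $\Nm_{K/E}x$ is one place above $\frp_v$ minus a multiple of the pull-back of $\fro$.
So there is a tuple $c=(c_s)$, in a finite set independent of $v$, such that
\[
\psi(\Frob_v)-\sum_sc_s\,\ell(s\Nm x)
\]
is a unit above $\frp_v$ in case (m), and is regular above $\frp_v$ in case (a).
In case (m), the divisor of this difference is supported above $\fro$ with equal multiplicities, so the difference is a constant.
In case (a), it is a differential with at most simple poles in a fixed finite set.
In both cases it lies in a finite group $C$ independent of $v$.

For each tuple $c$, consider the continuous homomorphism
\[
y\longmapsto\psi(\rec y)-\sum_sc_s\,\ell(s\Nm y_\infty)
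\]
on $\cU$, where $y_\infty\in U$ is the component above $\infty$.
The inverse images of $C$ are finitely many closed subgroups whose union is dense.
So they cover $\cU$, and one of them is open.
The corresponding homomorphism vanishes on an open subgroup of $\cU$.
This proves the existence of the $c_s$ and the last assertion.

For uniqueness in case (a), suppose that $\sum_sc_s\dlog s(y)=0$ for all $y\in T_E(F)$ close to $1$.
Take $y=1+z^nu^p$ with $u\in E$ and $p\nmid n$, divide by $nz^{n-1}dz$, and let $n\to\infty$.
We get $\sum_sc_ss(u)^p=0$ for all $u$, so all $c_s$ vanish by Dedekind's lemma.
In case (m), a non-trivial relation can be divided by the largest power of $p$ dividing its coefficients, since $(F^\sep)^\times$ has no $p$-torsion.
Applying $\dlog$ then contradicts case (a).
\end{proof}

Let $H$ be a model, and put $H^\ab=H/H^\der$.
Let $\Pi$ be the algebraic fundamental group of $H$, that is, the cocharacter lattice of a maximal torus modulo the coroots.
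Each $\Gal(F^\sep/F)$-stable subgroup $\Pi'$ with $p\Pi\subset\Pi'\subset\Pi$ is the fundamental group of a central, purely inseparable cover $H_{\Pi'}\to H$ over $F$.
The connecting map in flat cohomology for $H_{p\Pi}\to H$, followed by $\dlog$, is a Galois equivariant homomorphism
\[
\delta\colon H(F^\sep)\longrightarrow(\Pi/p\Pi)\otimes(F^\sep)^\times\hookrightarrow(\Pi/p\Pi)\otimes\Omega.
\]
On a maximal $F$-torus $T'$, it is induced by $X_*(T')\to\Pi/p\Pi$ and $\dlog$.
An element $g\in H(F)$ lifts to $H_{\Pi'}(F)$ if and only if $\delta(g)\in(\Pi'/p\Pi)\otimes\Omega$.
Indeed, this is the condition for a lift over $F^\sep$, and the lift is unique, hence Galois invariant.

\begin{proposition}\label{prop.key}
Let $H$ be a maximal model.
After enlarging $K$, there are a field $E$ as above, a surjective $F$-homomorphism $c^\ab\colon T_E\to H^\ab$, and a surjective Galois equivariant map $c\colon X_*(T_E)\to\Pi/p\Pi$ with the following property.
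If $x\in U$ is close to $1$ and $g\in\Gal_K$ lifts $\rec x$, then the image of $\varrho(g)$ in $H^\ab(F)$ is $c^\ab(\Nm x)$, and
\[
\delta(\varrho(g))=(c\otimes\dlog)(\Nm x).
\]
\end{proposition}

\begin{proof}
Let $\chi$ be a character of $H^\ab$ over $F^\sep$.
Then $\chi\circ\varrho$ is motivic and has values in $F^\sep$.
By Proposition \ref{prop.rat} and Lemma \ref{lem.chi}, it satisfies hypothesis (m) of Lemma \ref{lem.rec} for a suitable $E$.

Next let $\chi\in\Hom(\Pi,\bF_p)$, and put $\psi=\chi\circ\delta\circ\varrho$.
Over $F^\sep$, the group $H$ and the $\mu_p$-torsor over it defined by $\chi$ come from split groups over $\bF_p$.
The torsor is locally given by equations $y^p=u$, and the forms $\dlog u$ glue to a regular form $\sum_if_i\,df_i'$ over $\bF_p$.
Hence
\[
\psi(g)=\sum_if_i(\varrho(g))\,d\bigl(f_i'(\varrho(g))\bigr).
\]
By Lemma \ref{lem.der}, the additive character $\psi/dz$ is motivic.

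For generic $v$, the element $\varrho(\Frob_v)$ lies in a maximal $F$-torus.
By \eqref{eq.sep}, $\psi(\Frob_v)$ is then the logarithmic differential of an element of $Q^\sep$.
By Proposition \ref{prop.add}, almost all of these differentials are defined over one finite extension $E$ of $Q$, and their poles lie above $\frp_v$ or in a fixed finite set.
We may take $E$ Galois, as they are defined over $Q^\sep$.
They are fixed by the Cartier operator, so they lie in $\dlog E^\times$.
Thus $\psi$ satisfies hypothesis (a).

Choose one field $E$ for finite bases of both groups of characters, and enlarge $K$ so that $\gamma$ extends to $E$.
The hypotheses persist, since a generic place of the larger field has the same Frobenius element as the generic place below it.
Lemma \ref{lem.rec} gives maps
\[
X^*(H^\ab)\longrightarrow X^*(T_E),\qquad\Hom(\Pi,\bF_p)\longrightarrow X^*(T_E)/p.
\]
By the uniqueness in that lemma, they are additive and Galois equivariant.
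Let $c^\ab$ and $c$ be their duals.

A non-trivial character of $H^\ab$ has infinite image on $\Gal_K$, by Zariski density.
So the first map is injective, and $c^\ab$ is surjective.
Write the image of $c$ as $\Pi'/p\Pi$.
For every $\chi$ which kills $\Pi'$, the character $\chi\circ\delta\circ\varrho$ has finite image.
So $\varrho$ lifts to $H_{\Pi'}(F)$ on an open subgroup of $\Gal_K$, and $H_{\Pi'}$ is a model.
Maximality gives $\Pi'=\Pi$.
\end{proof}

\subsection{Proof of results}

\begin{theorem}\label{thm.open}
In a maximal model, $\varrho(\Gal^\geo_{K'})$ is open in $H(F)$.
Any two models with open image are isomorphic.
\end{theorem}

\begin{proof}
We may assume that $K'=K$ is as in Proposition \ref{prop.key}.
Put $\Gamma^0=\varrho(\Gal_K^\geo)$, and choose a compact open subgroup $\cK\subset H(F)$ containing it.
Let $\Delta$ be the intersection of $\cK$ with the image of $H^\scn(F)$.
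Its inverse image in $H^\scn(F)$ is compact.
By Proposition \ref{prop.der}, the group $\Gamma^0\cap\Delta$ has finite index in $\Delta$.
So it suffices to show that the abelian profinite group
\[
Y=\cK/\Delta\Gamma^0
\]
is finite.
It has an open pro-$p$ subgroup.
We are therefore reduced to proving that $Y$ has finite exponent and that its subgroup $Y^p$ of $p$-th powers is open.

The image of $\Gamma^0$ in $H^\ab(F)$ contains the image under $c^\ab$ of an open subgroup of $T_E(F)$, because $\rec(U)$ comes from inertia groups.
Since $c^\ab$ is surjective, the $m$-th power map of $H^\ab$ factors through it for some $m\ge1$.
Hence a fixed power of every element of $\cK$ lies in $\Gamma^0\cdot(\cK\cap H^\der(F))$.
The cokernel of $H^\scn(F)\to H^\der(F)$ embeds into the first flat cohomology group of a finite commutative group scheme, so it has finite exponent.
Thus $Y$ has finite exponent.

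Fix a maximal $F$-torus $T'\subset H$.
The product map $T'\times H^\scn\to H$ is smooth at the identity.
So every neighborhood of $1$ in $T'(F)\cap\cK$ maps onto a neighborhood of $1$ in $Y$.
It remains to show that every $u\in T'(F)$ close to $1$ has its image in $Y^p$.

Let $T''$ be the $F$-torus with cocharacter group
\[
X_*(T_E)\times_{\Pi/p\Pi}X_*(T').
\]
Since $c$ is surjective, $T''\to T'$ is surjective on cocharacters, and hence smooth.
So $u$ lifts to a point of $T''(F)$ close to $1$.
The image of this point in $T_E(F)$ is $\Nm x$ for some $x\in U$ close to $1$, and $\rec x$ lifts to an element of $\Gal_K^\geo$ close to $1$.
By Proposition \ref{prop.key}, we obtain $g\in\Gamma^0$ close to $1$ with $\delta(g)=\delta(u)$.
Thus $g^{-1}u$ lifts to a point of $H_{p\Pi}(F)$ close to $1$.

The $p$-th power map of $T'$ lifts to $T'\to H_{p\Pi}$.
The resulting product map $T'\times H^\scn\to H_{p\Pi}$ is smooth at the identity, because the cocharacter lattice of $H_{p\Pi}$ is generated by $pX_*(T')$ and the coroots.
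Hence $g^{-1}u\in u_1^p\Delta$ for some $u_1\in T'(F)\cap\cK$.
This proves that $Y^p$ is open, and with it the first assertion.

Now let $H_1$ and $H_2$ be models with open image.
On a common open subgroup of $\Gal_K$, the Zariski closure $H_3$ of the image of $(\varrho_1,\varrho_2)$ maps bijectively to both.
The image of $H_3(F)$ in $H_i(F)$ contains an open subgroup.
If the derivative of $H_3\to H_i$ were not bijective, this image would have Haar measure zero.
So both projections are isomorphisms.
\end{proof}

\begin{corollary}\label{cor.equi}
There is a model for which $\Gamma=\varrho(\Gal_{K'})$ is open in $H(F)$ and equals $\varrho(\Gal_{K'}^\geo)$.
For every continuous class function $f\colon\Gamma\to\mathbb C$, the average of $f(\varrho(\Frob_v))$ over the unramified places of $K'$ of degree $d$ tends to the integral of $f$ for the Haar probability measure of $\Gamma$.
Here $d$ tends to infinity through the multiples of the degree of the constant field of $K'$.
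\end{corollary}

\begin{proof}
In a maximal model, $\varrho(\Gal_{K'}^\geo)$ has finite index in the compact group $\varrho(\Gal_{K'})$.
The two groups become equal after a finite constant field extension.
Every finite quotient of $\Gamma$ then corresponds to an extension of $K'$ with no new constants.
Chebotarev's theorem for function fields gives the assertion for locally constant $f$, and the general case follows by uniform approximation.
\end{proof}

\begin{corollary}\label{cor.large}
If $p>r!\,(h\cdot r!)^r$, then $\iota$ is an isomorphism of algebraic groups for the model with open image.
\end{corollary}

\begin{proof}
By Lemma \ref{lem.exist}, there is a model $H_0$ for which $\iota$ is an isomorphism of algebraic groups.
Let $H\to H_0$ be a morphism from a maximal model.
Proposition \ref{prop.max} gives $\Lambda(H)=\Lambda$.
If $r=1$, there are no roots.
Otherwise $p$ is odd, and no root of $G$ is divisible by $p$ in $\Lambda$, since it pairs to $2$ with its coroot.
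So $H\to H_0$ is an isomorphism.
\end{proof}

\subsection{Examples with inseparable isogenies}
Let $A=\bF_q[t]$.

\begin{example}\label{ex.insep}
The Carlitz motive over $K=Q$ has $P_v=X-\pi_v$, where $\pi_v$ is the monic generator of $\frp_v$.
The elements $\pi_vt^{-\deg v}$ are dense in the group of one-units of $F$.
For the $p$-th tensor power of this motive, $\rho$ is Zariski dense in $\bG_m$ but takes values in $F^{\times p}$, so its image is not open.
Here $H=\bG_m$ and $\iota(x)=x^p$.
The Carlitz module for $\bF_q[t^{1/p}]$, regarded as a Drinfeld $A$-module of rank $p$ over $Q^{1/p}$, also has $H=\bG_m$, and $\iota(x)$ is the scalar matrix $x^{1/p}$.
Thus either of $\iota$ and $\iota^{-1}$ can fail to be algebraic.
\end{example}

\begin{example}
Let $M_0$ be the motive of a Drinfeld module of rank $p$ without complex multiplication, and let $D$ be Yu's division algebra.
By Zywina's theorem, the Sato--Tate group of $M_0\otimes M_0^\vee$ is $\PGL_1(D)$.
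It has no non-trivial characters, but the reduced norm maps $\Gamma$ onto an open subgroup of the infinite group $F^\times/F^{\times p}$.
So the commutator subgroup and the characters of $H$ do not determine $\Gamma$ up to finite index, and case (a) of Lemma \ref{lem.rec} is needed.
\end{example}

\section{Application to products of Drinfeld modules}

Let $\varphi$ be a Drinfeld $A$-module of rank $r$ over $K$ whose geometric endomorphism ring is $A$.
Its motive is pure of slope $1/(r\deg t)$.
The polynomial $P_v$ lies in $A[X]$, and its constant term generates $\frp_v^{\deg v/\deg\frp_v}$.
Yu \cite{Yu03} constructed a homomorphism from the Weil group of $K$ to $D^\times$, for a central division algebra $D$ of degree $r$ over $F$, under which the arithmetic Frobenius at $v$ has reduced characteristic polynomial $P_v$.
Its image is open by \cite[Theorem 1.1]{Zyw16}.

After a constant field extension, we may multiply the image of an element of degree $d$ by $t^{-d/(r\deg t)}\in F^\times$.
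The result has values in the maximal compact subgroup of $D^\times$.
It extends to a homomorphism
\[
\varrho_\varphi\colon\Gal_K\longrightarrow D^\times
\]
with open image.

\begin{theorem}\label{thm.joint}
Let $\varphi_1,\dots,\varphi_n$ be Drinfeld $A$-modules over $K$ of ranks $r_i\ge2$, with geometric endomorphism ring $A$ and pairwise non-isogenous over $\overline K$.
Let $D_i$ be their division algebras.
After a finite separable extension of $K$, the image of $\Gal_K^\geo$ under $(\varrho_{\varphi_1},\dots,\varrho_{\varphi_n})$ is an open subgroup of
\[
\Bigl\{(d_i)\in\prod_iD_i^\times\ :\ \Nrd d_1=\dots=\Nrd d_n\Bigr\},
\]
and the Frobenius classes are equidistributed in it.
\end{theorem}

\begin{proof}
The elements $\Nrd\varrho_{\varphi_i}(\Frob_v)\in Q^\times$ have the same divisor for all $i$.
So the characters $\Nrd\circ\varrho_{\varphi_i}$ agree after a finite extension, and their common image is open in $F^\times$.

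After a further extension, the Zariski closure $H_0$ of the joint image is connected.
By the Brauer--Nesbitt theorem, it is a model for the direct sum of the motives of the $\varphi_i$.
Let $H\to H_0$ be a morphism from a maximal model.
By Theorem \ref{thm.open} and Corollary \ref{cor.equi}, it suffices to prove that $H^\scn\to\prod_i\SL_1(D_i)$ is the projection onto a direct factor.

Each homomorphism $H\to D_i^\times$ has open image on $F$-points, so it is smooth and surjective.
It therefore identifies one simple factor of $H^\ad_{\Fb}$ with $\PGL_{r_i}$.
We must show that different indices give different factors.
Suppose that $i\ne j$ give the same one.
Then $r_i=r_j=r$, and for some character $\chi$ we have, over $\Fb$, either
\[
\varrho_{\varphi_j}\cong\chi\otimes\varrho_{\varphi_i},\qquad\text{or}\qquad r\ge3\ \text{ and }\ \varrho_{\varphi_j}\cong\chi\otimes\varrho_{\varphi_i}^\vee.
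\]

In the first case $\chi^r=1$.
So $\varphi_i$ and $\varphi_j$ have the same Frobenius polynomials over a finite extension of $K$.
By the Tate conjecture and semisimplicity at a prime of $A$ \cite{Tag95,Sta10}, they are isogenous, contrary to our assumption.

In the second case, Zariski density gives a place $v$ of relative degree one, good for both modules, at which the coefficient of $X$ in the polynomial $P_v$ of $\varphi_i$ is non-zero.
This coefficient lies in $A$ and has degree at most $(1-1/r)\deg v$, so it is prime to $\frp_v$.
Fix $\lambda\mid\frp_v$.
Then $P_v$ has a root $\alpha$ with $\ord_\lambda\alpha=1$.
The Frobenius eigenvalues of $\varphi_j$ are the elements $a/\alpha'$, for a fixed $a$ and the roots $\alpha'$ of $P_v$.
Comparing determinants gives $\ord_\lambda a=2/r$.
Thus $\ord_\lambda(a/\alpha)=2/r-1<0$, which is impossible because these eigenvalues are integral over $A$.
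\end{proof}

\begin{thebibliography}{BGHT11}

\bibitem[And86]{And86}
G.~W. Anderson, \emph{$t$-motives}, Duke Math. J. \textbf{53} (1986), 457--502.

\bibitem[BGHT11]{BGHT11}
T.~Barnet-Lamb, D.~Geraghty, M.~Harris, and R.~Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. Res. Inst. Math. Sci. \textbf{47} (2011), 29--98.

\bibitem[B\"oc13]{Boc13}
G.~B\"ockle, \emph{Algebraic Hecke characters and compatible systems of abelian mod $p$ Galois representations over global fields}, Manuscripta Math. \textbf{140} (2013), 303--331.

\bibitem[Del90]{Del90}
P.~Deligne, \emph{Cat\'egories tannakiennes}, The Grothendieck Festschrift II, Birkh\"auser, 1990, 111--195.

\bibitem[DF26]{DF26}
L.~Duan and J.~Fang, \emph{Galois representation of the product of two Drinfeld modules of generic characteristic}, with an appendix by X.~Li, arXiv:2603.27710.

\bibitem[Mau18]{Mau18}
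A.~Maurischat, \emph{Prolongations of $t$-motives and algebraic independence of periods}, Doc. Math. \textbf{23} (2018), 815--838.

\bibitem[MP25]{MP25}
M.~Mornev and R.~Pink, \emph{Weil representations associated to isocrystals over function fields}, arXiv:2507.20807.

\bibitem[Pin97]{Pin97}
R.~Pink, \emph{The Mumford--Tate conjecture for Drinfeld-modules}, Publ. Res. Inst. Math. Sci. \textbf{33} (1997), 393--425.

\bibitem[Pin98]{Pin98}
R.~Pink, \emph{Compact subgroups of linear algebraic groups}, J. Algebra \textbf{206} (1998), 438--504.

\bibitem[Ser81]{Ser81}
J.-P. Serre, \emph{Lettres \`a Ken Ribet du 1/1/1981 et du 29/1/1981}, {\OE}uvres IV, Springer, 2000, 1--20.

\bibitem[Ser94]{Ser94}
J.-P. Serre, \emph{Propri\'et\'es conjecturales des groupes de Galois motiviques et des repr\'esentations $\ell$-adiques}, Motives, Proc. Sympos. Pure Math. \textbf{55}, Part 1, 1994, 377--400.

\bibitem[Sta10]{Sta10}
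N.~Stalder, \emph{The semisimplicity conjecture for $A$-motives}, Compos. Math. \textbf{146} (2010), 561--598.

\bibitem[Tag95]{Tag95}
Y.~Taguchi, \emph{The Tate conjecture for $t$-motives}, Proc. Amer. Math. Soc. \textbf{123} (1995), 3285--3287.

\bibitem[Win95]{Win95}
J.-P. Wintenberger, \emph{Rel\`evement selon une isog\'enie de syst\`emes de repr\'esentations $\ell$-adiques associ\'es aux motifs}, Invent. Math. \textbf{120} (1995), 215--240.

\bibitem[Yu03]{Yu03}
J.-K. Yu, \emph{A Sato--Tate law for Drinfeld modules}, Compos. Math. \textbf{138} (2003), 189--197.

\bibitem[Zyw16]{Zyw16}
D.~Zywina, \emph{The Sato--Tate law for Drinfeld modules}, Trans. Amer. Math. Soc. \textbf{368} (2016), 2185--2222.

\end{thebibliography}

\end{document}
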